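\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title{Smooth Exhaustion of $\mathbb{C}$-Convex Domains and Lempert's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\C$-convex domain in $\C^n$ without complex lines, in particular every bounded one, is an increasing union of smoothly bounded strongly $\C$-convex domains. No boundary regularity is assumed. Consequently Lempert's theorem holds on all $\C$-convex domains: the Carath\'eodory distance equals the Lempert function, and the Carath\'eodory and Kobayashi metrics coincide. The exhaustion is built from relative extremal functions, whose sublevel sets are shown to be linearly convex.
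\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a domain in $\C^n$, $n\geq2$. It is called \emph{$\C$-convex} if every nonempty intersection of $\Omega$ with a complex line is connected and simply connected. It is called \emph{linearly convex} if its complement is a union of complex hyperplanes. Convex domains are $\C$-convex, and $\C$-convex domains are linearly convex. A bounded domain with a $C^\infty$ defining function $\rho$ is \emph{strongly $\C$-convex} (or strongly linearly convex) if, at every boundary point, the real Hessian of $\rho$ is positive definite on the complex tangent space.

Xiong \cite{Xiong} proved that the logarithm of the Bergman kernel $K_\Omega(z)$ of a bounded convex domain is a strictly convex exhaustion function. Its sublevel sets therefore approximate $\Omega$ by convex domains with real-analytic boundary. For $\C$-convex domains, the existence of any smooth approximation within the class is a long-standing problem (see \cite{APS,NPZ,Zn2}). The class is not closed under intersections or Minkowski sums. The Bergman kernel does not settle the matter either, since already on a planar dumbbell some of its sublevel sets are disconnected.

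Our main result solves this problem.

\begin{theorem}\label{th:main}
Let $\Omega\subset\C^n$ be a $\C$-convex domain which contains no complex line. Then there are strongly $\C$-convex domains $D_1\Subset D_2\Subset\cdots$ with $\bigcup_kD_k=\Omega$.
\end{theorem}

Jacquet \cite{Jacquet} proved this for bounded domains with $C^2$ boundary, and Pflug--Zwonek \cite{PZ} for the symmetrized bidisc. Gupta \cite{Gupta} has recently treated a further class of domains by mollifying the squared boundary distance.

Much of the interest in the problem comes from Lempert's theorem. Denote by $c_\Omega$ the Carath\'eodory pseudodistance, by $l_\Omega$ the Lempert function, and by $\gamma_\Omega$ and $\kappa_\Omega$ the Carath\'eodory and Kobayashi pseudometrics (see \cite{JP1}). Lempert proved that $c_\Omega=l_\Omega$ and $\gamma_\Omega=\kappa_\Omega$ on convex domains \cite{L1} and on strongly $\C$-convex domains \cite{L2} (see also \cite{KW}). Whether this holds on every bounded $\C$-convex domain is one of the problems of Znamenskii \cite{Zn2}; see also \cite{NPZ}. Individual examples such as the tetrablock \cite{EKZ} have required separate arguments.

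\begin{corollary}\label{cor:Lempert}
On every $\C$-convex domain $\Omega\subset\C^n$ we have $c_\Omega=l_\Omega$ and $\gamma_\Omega=\kappa_\Omega$.
\end{corollary}

In particular, the Kobayashi distance and the pluricomplex Green function are determined by the bounded holomorphic functions. The corollary applies, for instance, to the pentablock, which is $\C$-convex by Su \cite{Su}. It also extends to $\C$-convex domains the following estimates, which are known in the convex case.

\begin{corollary}\label{cor:Bergman}
Let $\Omega$ be a bounded $\C$-convex domain. Then the Kobayashi indicatrix $I_\Omega(z)=\{v:\kappa_\Omega(z;v)<1\}$ is convex, $K_\Omega(z)\geq1/\mathrm{vol}\,I_\Omega(z)$, and the Bergman metric dominates $\kappa_\Omega$.
\end{corollary}

A compact set is called $\C$-convex if its intersection with each complex line is connected and has connected complement in that line. The dual form of Theorem \ref{th:main} is as follows.

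\begin{corollary}\label{cor:compact}
A compact $\C$-convex set which is not contained in a complex hyperplane has a neighbourhood basis of strongly $\C$-convex domains.
\end{corollary}

The function that takes over the role of $\log K_\Omega$ is a relative extremal function. For a subset $A$ of an open set $X$, let $h_{A,X}$ be the upper semicontinuous regularization of
\[
\sup\{w:\ w\text{ is plurisubharmonic (psh) on }X,\ w\leq1,\ w|_A\leq0\}.
\]
We call the functions $w$ in this supremum \emph{competitors}.

\begin{theorem}\label{th:level}
Let $\Omega$ be as in Theorem \ref{th:main}, let $D\Subset\Omega$ be strongly $\C$-convex, and put $u=h_{D,\Omega}$.
\begin{itemize}
\item[$(1)$] For $0<t<1$, the set $\{u<t\}$ is a linearly convex domain, relatively compact in $\Omega$.
\item[$(2)$] On $\Sigma=\{0<u<1/160\}$, the function $u$ is locally of class $C^{1,9/10}$ and $du\neq0$. For every compact $Q\subset\Sigma$ there is $c>0$ such that
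\[
u(p+v)\geq u(p)+c|v|^{19/9}
\]
whenever $p\in Q$, $|v|\leq c$ and $\sum_j v_j\,\partial u/\partial z_j(p)=0$.
\end{itemize}
\end{theorem}

The estimates in (2) are close enough to quadratic ones that a mollification of $u$ has strongly $\C$-convex level sets. Since the number $1/160$ does not depend on $D$, the construction can be repeated until $\Omega$ is filled.

Several ideas in the proof have predecessors. Part (1) comes from a duality between the extremal functions of $\Omega$ and of its dual complement. Dualities of this kind were found by Lempert \cite{L3} and Momm \cite{Momm} in the smooth and convex cases. We derive ours from the Fantappi\`e isomorphism of Znamenskii \cite{Zn1} and Andersson \cite{Andersson}, by interpolation in the spirit of Zakharyuta \cite{Za}. For (2) we construct analytic curves by averaging, as Alexander--Wermer \cite{AW} and S\l odkowski \cite{Sl} did for hulls with convex fibres. Without convexity an average need not stay in the domain, so the main point is to show that the measures being averaged collapse to points. The resulting regularity is analogous to the uniform convexity and smoothness of spaces interpolated with a Hilbert space \cite{Pisier}.

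\section{Dual complements and extremal functions}

Write $z\cdot\ell=\sum_jz_j\ell_j$ and $H_\ell=\{z:z\cdot\ell=1\}$, and let $\|\cdot\|_K$ be the supremum norm on $K$. The dual complement of a set $X\ni0$ is
\[
X^*=\{\ell\in\C^n:\ z\cdot\ell\neq1\text{ for all }z\in X\}.
\]
An open set is called Runge if it is pseudoconvex and polynomials are dense in its space of holomorphic functions. We use three known results on complex convexity (see \cite[Chapters 2 and 3]{APS} and \cite[Sections 4.6 and 4.7]{Hor}).

\begin{itemize}
\item[(A)] A $\C$-convex domain $X\ni0$ is simply connected and Runge, and its image under a nonzero linear functional is simply connected. The map $X\mapsto X^*$ exchanges open and compact $\C$-convex sets containing $0$, and $X^{**}=X$. Compact $\C$-convex sets are polynomially convex.

\item[(B)] A strongly $\C$-convex domain $D$ is $\C$-convex. If $0\in D$, then $G=(\overline D)^*$ is strongly $\C$-convex, $G^*=\overline D$ and $D^*=\overline G$. On $\overline D\times\overline G$, the relation $z\cdot\ell=1$ is the graph of a bijection $\partial D\to\partial G$. For such a pair, $H_\ell$ is the complex tangent hyperplane of $\partial D$ at $z$, and $H_z$ is that of $\partial G$ at $\ell$.

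\item[(C)] (Znamenskii, Andersson.) If $X\ni0$ is a $\C$-convex domain, then every $f\in\mathcal O(X)$ has the form $f(z)=\Lambda\big(\ell\mapsto(1-z\cdot\ell)^{-1}\big)$ for some analytic functional $\Lambda\in\mathcal O'(X^*)$.
\end{itemize}

We also need three known results from pluripotential theory.

\begin{itemize}
\item[(D)] (See \cite[Chapter 1]{Stout}.) If $w$ is psh on a Runge domain, then each set $\{w<t\}$ is Runge, and each compact set $\{w\leq t\}$ is polynomially convex. By Bremermann's theorem, a continuous psh function near a polynomially convex compact set is a uniform limit on that set of functions $\max_jc_j\log|b_j|$, where $c_j>0$ and the $b_j$ are finitely many polynomials.

\item[(E)] (Poletsky \cite{Poletsky}.) If $A$ is an open subset of a domain $X$, then $h_{A,X}(z)$ is the infimum of the normalized length of $\{t\in\partial\D:f(t)\notin A\}$ over all $f\in\mathcal O(\overline\D,X)$ with $f(0)=z$.

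\item[(F)] (The cross theorem; see \cite{JP2}.) Let $A_j$ be a nonempty open subset of a pseudoconvex domain $X_j$, $j=1,2$. Then every holomorphic function on $(A_1\times X_2)\cup(X_1\times A_2)$ extends holomorphically to the connected set $\{(z,\ell):h_{A_1,X_1}(z)+h_{A_2,X_2}(\ell)<1\}$.
\end{itemize}

For a germ $f=\sum f_\alpha z^\alpha$ at $0$ and a polynomial $b=\sum b_\alpha\ell^\alpha$, put
\[
\langle f,b\rangle=\sum_\alpha\frac{\alpha!}{|\alpha|!}f_\alpha b_\alpha.
\]
This pairing is symmetric on polynomials, and $\langle(1-z\cdot\ell)^{-1},b\rangle=b(\ell)$ for fixed $\ell$.

\begin{lemma}\label{lm:pairing}
Let $X\ni0$ be a $\C$-convex domain and $U$ a bounded neighbourhood of $X^*$. There are a compact set $K\subset X$ and a constant $C$ such that $|\langle a,b\rangle|\leq C\|a\|_K\|b\|_U$ for all polynomials $a,b$.
\end{lemma}

\begin{proof}
If $f$ and $\Lambda$ are as in (C), comparison of Taylor coefficients gives $\langle f,b\rangle=\Lambda(b)$. Hence the continuous functionals $f\mapsto\langle f,b\rangle$ with $\|b\|_U\leq1$ are pointwise bounded on the Fr\'echet space $\mathcal O(X)$. By the Banach--Steinhaus theorem they are equicontinuous.
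\end{proof}

\begin{lemma}\label{lm:glue}
Suppose that $h=h_{A,X}$ is continuous and vanishes on $A$. Let $0<s<1$ and $X_s=\{h<s\}$. Then every component of $X_s$ meets $A$, and
\[
h_{A,X_s}\leq\frac hs\ \text{ on }X_s,\qquad h_{X_s,X}\leq\frac{h-s}{1-s}\ \text{ on }X\setminus X_s.
\]
\end{lemma}

\begin{proof}
Let $w$ be a competitor for $h_{A,X_s}$. The function equal to $\max\{sw,h\}$ on $X_s$ and to $h$ elsewhere is a competitor for $h$, so $sw\leq h$. This gives the first inequality. It also gives the assertion on components, since we could take $w=1$ on a component missing $A$.

Next let $w=h_{X_s,X}$, which vanishes on the open set $X_s$, and let $0<s'<s$. Consider the function equal to $\max\{h,s'+(1-s)w\}$ on $\{h>s'\}$ and to $h$ elsewhere. It coincides with $h$ on $X_s$, so it is a competitor for $h$. Letting $s'\to s$ gives the second inequality.
\end{proof}

Until the end of Section \ref{sec:level}, $\Omega$ and $D$ are as in Theorem \ref{th:level}, with $0\in D$. We put
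\[
E=\Omega^*,\qquad G=(\overline D)^*,\qquad u=h_{D,\Omega},\qquad V=h_{E,G},\qquad\Omega_s=\{u<s\}.
\]
Thus $E$ is a compact subset of $G$. We extend $u$ by $1$ outside $\Omega$. Constants may depend on $D$ and $\Omega$.

\begin{lemma}\label{lm:Holder}
We have $u\leq C\dist(\cdot,D)$ and $|u(z)-u(z')|\leq C|z-z'|^{1/2}$ on $\C^n$. For $0<s<1$, the set $\{u\leq s\}$ is compact in $\Omega$, and $\Omega_s$ is connected.
\end{lemma}

\begin{proof}
Suppose that $B(a,r_1)\subset D$ and $B(a,r_2)\subset\Omega$, with $r_1<r_2$. Since $\sup_{B(a,r)}u$ is convex in $\log r$,
\begin{equation}\label{eq:spheres}
u(z)\leq\frac{\log^+(|z-a|/r_1)}{\log(r_2/r_1)},\qquad z\in B(a,r_2).
\end{equation}
Applying this to balls of a fixed small radius internally tangent to $\partial D$, we get the first assertion.

Let $0\neq\ell\in E$ and $\lambda(z)=1-z\cdot\ell$. By compactness, $c\leq|\lambda|\leq1/c$ on $\overline D$, with $c>0$ independent of $\ell$. The domain $Y=\lambda(\Omega)$ is simply connected and omits $0$, so its complement meets every circle centred at $0$. Let $\eta$ be the harmonic measure of $\{|\lambda|=c\}$ in $Y\cap\{|\lambda|<c\}$, extended by $1$ to the rest of $Y$. Then $1-\eta\circ\lambda$ is a competitor for $u$, and Beurling's projection theorem gives $\eta\leq C|\lambda|^{1/2}$. The same argument applies to $1/\lambda$. Hence
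\begin{equation}\label{eq:Beurling}
1-u(z)\leq C\min\big\{|1-z\cdot\ell|^{1/2},\,|1-z\cdot\ell|^{-1/2}\big\},\qquad z\in\Omega,\ \ell\in E.
\end{equation}

Every point of $\partial\Omega$ lies on some $H_\ell$ with $\ell\in E$, so $1-u\leq C\dist(\cdot,\partial\Omega)^{1/2}$ on $\Omega$. Moreover $E$ spans $\C^n$, because $\Omega=E^*$ contains no complex line. Thus \eqref{eq:Beurling} also shows that $u(z)\to1$ as $|z|\to\infty$.

We now use Walsh's translation argument \cite{Walsh}. For $|v|\leq1$ and a large constant $C$ independent of $v$, consider
\[
w=\max\{u,\ u(\cdot+v)-C|v|^{1/2}\}\quad\text{on }\Omega.
\]
It vanishes on $D$, equals $u$ where $\dist(\cdot,\partial\Omega)<2|v|$, and is psh where $\dist(\cdot,\partial\Omega)>|v|$. So it is a competitor, and $w\leq u$. This is the H\"older estimate. Compactness of $\{u\leq s\}$ follows, and $\Omega_s$ is connected by Lemma \ref{lm:glue}.
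\end{proof}

\section{Duality of extremal functions}

The following lemma will be applied twice, with the two domains interchanged.

\begin{lemma}\label{lm:interpolation}
Let $X_1,X_2$ be $\C$-convex domains containing $0$, with $X_2^*\subset X_1$ and $X_1^*\subset X_2$. Let $h$ be psh on $X_1$, with $0\leq h<1$ and $h=0$ on $X_2^*$. Suppose that $\ell\in X_2$, $0<t<1$, and $H_\ell$ does not meet $\{h<t\}$. Then $w(\ell)\leq1-t$ for every psh function $w\leq1$ on $X_2$ with $w\leq0$ on $X_1^*$.
\end{lemma}

\begin{proof}
The open set $\{(z,\tau)\in X_1\times(\C\setminus\{0\}):h(z)<\log|\tau|\}$ is pseudoconvex. The function $(1-z\cdot\ell)^{-1}$ is holomorphic on its slice $\tau=e^t$, so by Cartan's theorem it extends to a holomorphic function $F(z,\tau)$ on the whole set. Since $h(0)=0$, for each polynomial $b$ the function
\[
\beta(\tau)=\langle F(\cdot,\tau),b\rangle
\]
is holomorphic for $|\tau|>1$. It satisfies $\beta(e^t)=b(\ell)$.

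Fix $0<\varepsilon<t$. Choose a neighbourhood $U_1\Subset\{h<\varepsilon\}$ of $X_2^*$ and a neighbourhood $U_2\Subset\{w<\varepsilon\}$ of $X_1^*$. Lemma \ref{lm:pairing} gives compact sets $K_j\subset X_j$ such that
\[
|\langle a,b\rangle|\leq C\|a\|_{U_1}\|b\|_{K_2},\qquad|\langle a,b\rangle|\leq C\|a\|_{K_1}\|b\|_{U_2}
\]
for all polynomials $a,b$. Choose $s\in(t,1)$ with $K_1\subset\{h<s\}$. The sets $\{h<\varepsilon\}$ and $\{h<s\}$ are Runge. So we may take $a=F(\cdot,\tau)$ in the first inequality when $|\tau|=e^\varepsilon$, and in the second when $|\tau|=e^s$. The three circles theorem gives
\[
|b(\ell)|\leq C'\|b\|_{K_2}^{1-\sigma}\|b\|_{U_2}^\sigma,\qquad\sigma=\frac{t-\varepsilon}{s-\varepsilon}\geq t-\varepsilon,
\]
with $C'$ independent of $b$. Applying this to the powers of $b$, we may take $C'=1$.

Approximate $w$ from above by smooth psh functions near the polynomial hull of $K_2\cup\overline{U_2}\cup\{\ell\}$, and use Bremermann's theorem. We obtain
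\[
w(\ell)\leq(1-\sigma)\max_{K_2}w+\sigma\max_{\overline{U_2}}w\leq1-t+2\varepsilon.
\]
Now let $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{pr:dual}
The following properties hold.
\begin{itemize}
\item[$(1)$] $V(\ell)=\sup_{H_\ell}(1-u)$ for $\ell\in G\setminus\{0\}$. The function $V$ is continuous, vanishes on $E$, tends to $1$ at $\partial G$, and is $\frac12$-H\"older on $\{V\geq1/4\}$.
\item[$(2)$] If $0<u(p)<1$, there is $\ell\in G$ with $p\cdot\ell=1$ and $V(\ell)=1-u(p)$.
\item[$(3)$] For $0<s<1$, the function $1-z\cdot\ell$ has a holomorphic logarithm $L_s$ on
\[
W_s=\{(z,\ell)\in\Omega\times G:\ u(z)/s+V(\ell)<1\}.
\]
On $D\times G$, $L_s$ is the branch which vanishes for $z=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\widetilde V(\ell)=\sup_{H_\ell}(1-u)$ and $\widetilde V(0)=0$. Since $1-u$ is continuous and tends to $0$ at infinity, $\widetilde V$ is continuous. It equals $0$ on $E$ and $1$ on $\partial G$. If $\widetilde V(\ell)\geq1/4$, the supremum is attained at a point $z$ of the compact set $\{u\leq3/4\}$. For $\ell'$ near $\ell$ we have $z/(z\cdot\ell')\in H_{\ell'}$, so Lemma \ref{lm:Holder} gives
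\[
\widetilde V(\ell')\geq\widetilde V(\ell)-C|\ell-\ell'|^{1/2}.
\]
By Lemma \ref{lm:interpolation} with $(X_1,X_2,h)=(\Omega,G,u)$, every competitor for $V$ is at most $\widetilde V$. Hence $V\leq\widetilde V$. In particular $V=0$ on $E$, and $V<1$ on $G$ by the maximum principle.

We next prove (3). For $\ell\in E$, the function $1-z\cdot\ell$ has a logarithm on the simply connected domain $\Omega$. Since $\Omega_s\Subset\Omega$, it still has a logarithm on $\Omega_s$ for all $\ell$ in some open set $U$ with $E\subset U\subset G$. For $\ell\in G$ it has a logarithm on $D$. Normalize these branches to vanish at $z=0$. Together they define a holomorphic function on
\[
(\Omega_s\times U)\cup(D\times G).
\]
By (F), this function extends to $\{h_{D,\Omega_s}(z)+h_{U,G}(\ell)<1\}$, where it remains a logarithm of $1-z\cdot\ell$. The latter set contains $W_s$, by Lemma \ref{lm:glue} and the inequality $h_{U,G}\leq V$.

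In particular $z\cdot\ell\neq1$ on $W_s$. Letting $s\to1$, we get
\begin{equation}\label{eq:incidence}
u(z)+V(\ell)\geq1\qquad\text{whenever }\ell\in G\text{ and }z\cdot\ell=1.
\end{equation}
Thus $V=\widetilde V$ on $G$, which proves (1).

Finally, apply Lemma \ref{lm:interpolation} with $(X_1,X_2,h)=(G,\Omega,V)$ and $w=u$. It shows that $H_p$ meets $\{V<t\}$ for every $t\in(1-u(p),1)$. The sets $\{V\leq t\}$ are compact in $G$, so $H_p$ contains a point $\ell$ with $V(\ell)\leq1-u(p)$. Equality holds by \eqref{eq:incidence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:level}/(1)]
By Lemma \ref{lm:Holder}, $\Omega_t$ is a relatively compact subdomain of $\Omega$. A point outside $\Omega$ lies on a hyperplane missing $\Omega$. A point $p\in\Omega\setminus\Omega_t$ lies on the hyperplane $H_\ell$ given by Proposition \ref{pr:dual}/(2), and $u\geq u(p)\geq t$ on $H_\ell$ by \eqref{eq:incidence}.
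\end{proof}

It will be convenient to extend $V$ across $\partial G$. As $G$ is strongly pseudoconvex, it has a smooth defining function $\rho$ which is psh near $\overline G$. After multiplying $\rho$ by a large constant, we have $1+\rho\leq0$ on $E$, and hence $1+\rho\leq V$ on $G$. We set $V=1+\rho$ outside $G$. Then $V$ is continuous and psh near $\overline G$, and
\begin{equation}\label{eq:Vbound}
V\leq1+\max\{\rho,0\}.
\end{equation}

\section{Extremal curves}

Let $S=\{\zeta\in\C:0<\re\zeta<1/2\}$, and denote its boundary lines by $\Gamma_0=\{\re\zeta=0\}$ and $\Gamma_1=\{\re\zeta=1/2\}$. An \emph{extremal curve} is a pair of holomorphic maps $\phi:S\to\Omega$ and $\psi:S\to G$ such that
\begin{equation}\label{eq:curve}
\phi(\zeta)\cdot\psi(\zeta)=1,\qquad u(\phi(\zeta))=\re\zeta,\qquad V(\psi(\zeta))=1-\re\zeta.
\end{equation}
Extremal curves are uniformly bounded. They form a family which is invariant under vertical translations of $S$ and compact under locally uniform convergence.

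\begin{proposition}\label{pr:curve}
Suppose that $\theta=u(p)\in(0,1/2)$ and that $p$ is not a local minimum point of $u$. Then there is an extremal curve with $\phi(\theta)=p$.
\end{proposition}

\begin{proof}
Take $\ell_0\in G$ with $p\cdot\ell_0=1$ and $V(\ell_0)=1-\theta$. Choose $p_k\to p$ and numbers $\theta_k$ with $u(p_k)<\theta_k<\theta$; then $\theta_k\to\theta$. Let $\omega_k$ be the harmonic measure of $S$ at $\theta_k$, so that $\omega_k(\Gamma_1)=2\theta_k$.

\emph{Step 1: two families of measures.} By Lemma \ref{lm:glue}, $h_{D,\Omega_{1/2}}(p_k)<2\theta_k$. So (E) gives $f\in\mathcal O(\overline\D,\Omega_{1/2})$ with $f(0)=p_k$, and a set $I\subset\partial\D$ of normalized length $2\theta_k$, such that $f(\partial\D\setminus I)\subset D$.

Let $\chi:\D\to S$ be the holomorphic function with $\chi(0)=\theta_k$ whose real part is the Poisson integral of $\frac12\mathbf 1_I$. Its boundary values lie in $\Gamma_1$ a.e.\ on $I$, and in $\Gamma_0$ a.e.\ off $I$. Regard $f$ and $\chi$ as random variables on $\partial\D$. Then $\chi$ has distribution $\omega_k$. Let $\mu^k_\zeta$ be the conditional distribution of $f$ given $\chi=\zeta$, and put
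\[
T_ka(\zeta)=\int a\,d\mu^k_\zeta,\qquad\zeta\in\partial S,
\]
for a polynomial $a$. For every $q\in H^\infty(S)$,
\[
\int_{\partial S}(T_ka)\,q\,d\omega_k=\frac1{2\pi}\int_{\partial\D}(a\circ f)(q\circ\chi)\,|dt|=a(p_k)\,q(\theta_k).
\]
Map $S$ conformally onto $\D$, sending $\theta_k$ to $0$. This identity then says that the negative Fourier coefficients of $T_ka$ vanish. Hence
\[
T_ka\in H^\infty(S),\qquad T_ka(\theta_k)=a(p_k).
\]
The measures $\mu^k_\zeta$ are carried by a compact set $K_k\subset\Omega_{1/2}$, and by $D$ when $\zeta\in\Gamma_0$.

Lemma \ref{lm:glue} also gives $h_{\{V<1/2\},G}(\ell_0)\leq1-2\theta<1-2\theta_k$. We repeat the construction in $G$, with the roles of $\Gamma_0$ and $\Gamma_1$ exchanged. This yields probability measures $\nu^k_\zeta$, carried by a compact set $K_k'\subset G$, and by $\{V<1/2\}$ when $\zeta\in\Gamma_1$. For polynomials $b$, the functions $T_k'b(\zeta)=\int b\,d\nu^k_\zeta$ belong to $H^\infty(S)$ and satisfy $T'_kb(\theta_k)=b(\ell_0)$.

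\emph{Step 2: their fibre product.} Define the probability measure
\[
m_k=\int_{\partial S}\mu^k_\zeta\otimes\nu^k_\zeta\,d\omega_k(\zeta).
\]
Since $(T_ka)(T_k'b)\in H^\infty(S)$, we have
\begin{equation}\label{eq:represent}
\int g\,dm_k=g(p_k,\ell_0)
\end{equation}
for $g(z,\ell)=a(z)b(\ell)$, and hence for every polynomial $g$. The support of $m_k$ and the point $(p_k,\ell_0)$ lie in the compact set
\[
(\overline D\times K_k')\cup(K_k\times\{V\leq1/2\})\cup\{(p_k,\ell_0)\},
\]
on which $u+V<1$ and $u<1/2$. For $s=s(k)$ close to $1$, this set is contained in the Runge open set $W_s\cap\{u<1/2\}$. Therefore \eqref{eq:represent} holds for all functions holomorphic there.

Fix $M$ with $\log|1-z\cdot\ell|\leq M-1$ on $\{u\leq1/2\}\times\overline G$, and take
\[
g=\frac1{M-L_s}.
\]
Then $\re g>0$. Also $g(p_k,\ell_0)\to0$, because $p_k\cdot\ell_0\to1$. Thus $\int\re g\,dm_k\to0$.

On $D\times G$, the function $L_s$ does not depend on $s$. For each $\varepsilon>0$ it is bounded on the part where $|1-z\cdot\ell|\geq\varepsilon$. Indeed, each point of the closure of that part has a neighbourhood which carries a bounded branch of the logarithm and meets $D\times G$ in a connected set. Consequently $\re g\geq c(\varepsilon)>0$ there, and we conclude that
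\begin{equation}\label{eq:small}
\int_{\Gamma_0}\iint|1-z\cdot\ell|\,d\mu^k_\zeta(z)\,d\nu^k_\zeta(\ell)\,d\omega_k(\zeta)\longrightarrow0.
\end{equation}

\emph{Step 3: collapse to points.} By (B) and compactness, for each $\varepsilon>0$ there is $C_\varepsilon$ such that
\[
|z-z'|\leq\varepsilon+C_\varepsilon\big(|1-z\cdot\ell|+|1-z'\cdot\ell|\big),\qquad z,z'\in\overline D,\ \ell\in\overline G.
\]
The same holds with $D$ and $G$ interchanged. Let $\phi_k(\zeta)$ and $\psi_k(\zeta)$ be the barycentres of $\mu_\zeta^k$ and $\nu^k_\zeta$. By Step 1 they extend to uniformly bounded holomorphic maps on $S$. Integrate the last inequality against $\mu^k_\zeta\otimes\mu^k_\zeta\otimes\nu^k_\zeta$, treat its dual version in the same way, and use \eqref{eq:small}. We obtain
\[
\int_{\Gamma_0}\Big(\int|z-\phi_k(\zeta)|\,d\mu^k_\zeta+\int|\ell-\psi_k(\zeta)|\,d\nu_\zeta^k\Big)\,d\omega_k\longrightarrow0.
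\]

For fixed polynomials $a,b$, consider the holomorphic functions
\[
T_ka-a\circ\phi_k,\qquad T'_kb-b\circ\psi_k,\qquad1-\phi_k\cdot\psi_k.
\]
They are uniformly bounded on $S$, and their norms in $L^1(\Gamma_0,\omega_k)$ tend to $0$. The harmonic measure at any fixed point of $S$ is comparable with $\omega_k$, uniformly in $k$. By the Poisson inequality for the logarithm of the modulus, the three sequences tend to $0$ at every point of $S$.

Pass to a subsequence with $\phi_k\to\phi$ and $\psi_k\to\psi$. Then $\phi(\theta)=p$, $\psi(\theta)=\ell_0$ and $\phi\cdot\psi=1$. The three lines theorem, applied to $T_ka$ and $T_k'b$, gives for $x=\re\zeta$
\[
|a(\phi(\zeta))|\leq\|a\|_{\overline D}^{1-2x}\,\|a\|_{\{u\leq1/2\}}^{2x},\qquad
|b(\psi(\zeta))|\leq\|b\|_{\overline G}^{1-2x}\,\|b\|_{\{V\leq1/2\}}^{2x}.
\]
All four compact sets here are polynomially convex. Hence $\phi(S)\subset\{u\leq1/2\}$ and $\psi(S)\subset\overline G$. Moreover, the cluster values of $\phi$ as $x\to0$ lie in $\overline D$, and those of $\psi$ as $x\to1/2$ lie in $\{V\leq1/2\}$.

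The maximum principle for bounded subharmonic functions on $S$ now gives
\[
u\circ\phi\leq\re\zeta,\qquad V\circ\psi\leq1-\re\zeta.
\]
Both are equalities at $\zeta=\theta$, and hence on all of $S$.
\end{proof}

\section{Proof of Theorem \ref{th:level}/(2)}\label{sec:level}

Put $\theta_0=1/160$ and $r=19/10$. In this section $(\phi,\psi)$ is an extremal curve, $\zeta_0\in S$ satisfies $\theta=\re\zeta_0<\theta_0$, and
\[
p=\phi(\zeta_0),\qquad\ell=\psi(\zeta_0).
\]
The constants do not depend on the curve.

\begin{lemma}\label{lm:upper}
For all sufficiently small $v\in\C^n$,
\begin{align}
u(p+v)&\leq u(p)+C|v|^{r/2},\label{eq:up1}\\
u(p+v)&\leq u(p)+C|v|^{r}\qquad\text{if }v\cdot\ell=0,\label{eq:up2}\\
V(\ell+v)&\leq V(\ell)+C|v|^{r}\qquad\text{if }p\cdot v=0.\label{eq:up3}
\end{align}
\end{lemma}

\begin{proof}
Assume $v\neq0$. For \eqref{eq:up2}, set
\[
\xi(\zeta)=|v|^{8(\zeta-\zeta_0)}\big(v-(v\cdot\psi(\zeta))\,\phi(\zeta)\big).
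\]
Then $\xi(\zeta_0)=v$ and $\xi\cdot\psi=0$. Since $8\theta\leq1/20$, we have
\[
|\xi|\leq C|v|^{r/2}\ \text{ on }S,\qquad|\xi|\leq C|v|^4\ \text{ on }\Gamma_1.
\]
For small $v$, the map $\phi+\xi$ takes values in a compact subset of $\Omega$. So $u(\phi+\xi)-\re\zeta$ is bounded and subharmonic on $S$, and it suffices to bound its nontangential limits almost everywhere.

On $\Gamma_1$ these limits are at most $C|v|^2$, by the H\"older estimate in Lemma \ref{lm:Holder}. On $\Gamma_0$, the boundary values satisfy $\phi\cdot\psi=1$ and $\psi\in\overline G$. They also satisfy $u(\phi)=0$, and this forces $\phi\in\overline D$. Indeed, $\overline D$ is polynomially convex, so at any point of $\Omega\setminus\overline D$ some competitor $c\log|a|$ is positive. (If $\Omega$ is unbounded, apply this in $\Omega_{1/2}$ and use Lemma \ref{lm:glue}.)

By (B), it follows that $\phi\in\partial D$ and that $\xi$ is a complex tangent vector at $\phi$. Thus on $\Gamma_0$
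\[
u(\phi+\xi)\leq C\dist(\phi+\xi,D)\leq C|\xi|^2\leq C|v|^r.
\]
This proves \eqref{eq:up2}.

For \eqref{eq:up1}, take $\xi=|v|^{8(\zeta-\zeta_0)}v$ and use $u(\phi+\xi)\leq C|\xi|$ on $\Gamma_0$.

For \eqref{eq:up3}, take $\xi=|v|^{8(\zeta-\zeta_0)}\big(v-(\phi\cdot v)\psi\big)$ and consider the subharmonic function $V(\psi+\xi)-1+\re\zeta$. On $\Gamma_1$ we use the H\"older estimate in Proposition \ref{pr:dual}/(1). On $\Gamma_0$, the vector $\xi$ is complex tangent to $\partial G$ at $\psi$, so \eqref{eq:Vbound} gives $V(\psi+\xi)\leq1+C|\xi|^2$.
\end{proof}

\begin{lemma}\label{lm:expansion}
Let $\theta$ vary in a compact subset of $(0,\theta_0)$, on which the constants may depend. Then $\kappa=\phi'(\zeta_0)\cdot\ell$ satisfies $c\leq|\kappa|\leq C$, and for $|v|\leq c$,
\begin{gather}
\big|u(p+v)-u(p)-\re(v\cdot\ell/\kappa)\big|\leq C|v|^r,\label{eq:expansion}\\
u(p+v)\geq u(p)+c|v|^{r/(r-1)}\qquad\text{if }v\cdot\ell=0.\label{eq:strict}
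\end{gather}
\end{lemma}

\begin{proof}
Suppose that $\kappa=0$. For small $\tau>0$, the point $\phi(\zeta_0-\tau)$ then lies within distance $C\tau^2$ of $H_\ell$. At this point $u=\theta-\tau$, whereas $u\geq\theta$ on $H_\ell$ by \eqref{eq:incidence}. Applying \eqref{eq:up1} at $\phi(\zeta_0-\tau)$ gives $\tau\leq C\tau^r$, which is false for small $\tau$. So $\kappa\neq0$, and the uniform bounds follow from compactness of the family of extremal curves.

Differentiating $\phi\cdot\psi=1$ gives $p\cdot\psi'(\zeta_0)=-\kappa$. By the implicit function theorem, the equation $(p+v)\cdot\psi(\zeta)=1$ has a solution
\[
\zeta=\zeta_0+v\cdot\ell/\kappa+O(|v|^2).
\]
The vector $p+v-\phi(\zeta)$ has size $O(|v|)$ and is annihilated by $\psi(\zeta)$. Hence \eqref{eq:incidence} and \eqref{eq:up2} give
\[
\re\zeta\leq u(p+v)\leq\re\zeta+C|v|^r,
\]
which proves \eqref{eq:expansion}. Solving $\phi(\zeta)\cdot(\ell+\eta)=1$ instead, and using \eqref{eq:up3}, we get for small $\eta$
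\begin{equation}\label{eq:dualexp}
V(\ell+\eta)\leq V(\ell)+\re(p\cdot\eta/\kappa)+C|\eta|^r.
\end{equation}

Now let $v\cdot\ell=0$ and $v\neq0$. For $t>0$ put
\[
\eta=\frac{\kappa t}{|v|}\Big(\bar v-\big((p+v)\cdot\bar v\big)\,\ell\Big).
\]
Then $|\eta|\leq Ct$ and $(p+v)\cdot\eta=0$. It follows that $(p+v)\cdot(\ell+\eta)=1$ and $p\cdot\eta=-v\cdot\eta=-\kappa t|v|$. By \eqref{eq:incidence} and \eqref{eq:dualexp},
\[
u(p+v)\geq1-V(\ell+\eta)\geq u(p)+t|v|-Ct^r.
\]
The choice $t=(|v|/2C)^{1/(r-1)}$ gives \eqref{eq:strict}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:level}/(2)]
We first show that every point of $\Sigma$ lies on an extremal curve. By compactness of the family of curves, the set $O$ of exceptional points of $\Sigma$ is open. By Proposition \ref{pr:curve}, each point of $O$ is a local minimum point of $u$. Hence $u$ takes only countably many values on $O$, and by continuity it is constant on each ball in $O$.

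Suppose that $O\neq\emptyset$. Enlarge a ball in $O$ until its boundary contains a point $p\notin O$. Since $u$ is constant on the closed ball, $p\in\Sigma$. Thus $p$ lies on an extremal curve, and \eqref{eq:expansion} shows that $u$ is differentiable at $p$ with $du(p)\neq0$. This is impossible for a function which is constant on a ball touching $p$.

Therefore \eqref{eq:expansion} and \eqref{eq:strict} hold at every $p\in\Sigma$, locally uniformly. Comparing the expansions \eqref{eq:expansion} at nearby points $p,p'$ on the ball $B(p,2|p-p'|)$, we get
\[
|du(p)-du(p')|\leq C|p-p'|^{r-1}.
\]
The complex tangent space at $p$ is $\{v\cdot\ell=0\}$. Since $r-1=9/10$ and $r/(r-1)=19/9$, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{th:main} and the corollaries}

\begin{lemma}\label{lm:smooth}
In the setting of Theorem \ref{th:level}, there is a strongly $\C$-convex domain $D'$ with $\{u<\theta_0/4\}\subset D'\Subset\Omega$.
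\end{lemma}

\begin{proof}
Let $u_\delta$ be a standard mollification of $u$ at scale $\delta$, and put $\alpha=9/10$ and $q=19/9$. The functions $u_\delta$ converge uniformly to $u$. So for small $\delta$, the level set $\{u_\delta=\theta_0/2\}$ lies in the compact set
\[
Q=\{\theta_0/3\leq u\leq2\theta_0/3\}\subset\Sigma,
\]
and $du_\delta\neq0$ on $Q$. Let $D'$ be the component of $\{u_\delta<\theta_0/2\}$ which contains the connected set $\{u<\theta_0/4\}$. It is smoothly bounded and relatively compact in $\Omega$. It remains to check the Hessian condition.

Let $z\in Q$, and let $v$ be a unit vector with $\partial u_\delta(z)\cdot v=0$. If $|y-z|\leq\delta$, then $|\partial u(y)\cdot v|\leq C\delta^\alpha$. Since $|\partial u|$ is bounded below near $Q$, there is a vector $v_y$ with
\[
\partial u(y)\cdot v_y=0,\qquad|v_y-v|\leq C\delta^\alpha.
\]
Write $\Delta_t^vu(y)=u(y+tv)+u(y-tv)-2u(y)$ for small $t>0$. Theorem \ref{th:level}/(2) gives $\Delta_t^{v_y}u(y)\geq ct^q$. The derivative of $\Delta_t^vu(y)$ with respect to $v$ is
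\[
t\big(du(y+tv)-du(y-tv)\big)=O(t^{1+\alpha}).
\]
Hence
\[
\Delta_t^vu(y)\geq ct^q-Ct^{1+\alpha}\delta^\alpha.
\]
Averaging over $y$, we get the same lower bound for $\Delta^v_tu_\delta(z)$.

The fourth derivatives of $u_\delta$ are $O(\delta^{\alpha-3})$ near $Q$. By Taylor's formula,
\[
\mathrm{Hess}\,u_\delta(z)(v,v)\geq ct^{q-2}-Ct^{\alpha-1}\delta^\alpha-Ct^2\delta^{\alpha-3}.
\]
With $t=\delta^2$, the right side equals $c\delta^{2/9}-C\delta^{7/10}-C\delta^{19/10}$. This is positive for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume that $0\in\Omega$. Let $D_1\Subset\Omega$ be a ball centred at $0$. Given $D_k$, put $u_k=h_{D_k,\Omega}$ and use Lemma \ref{lm:smooth} to choose a strongly $\C$-convex domain $D_{k+1}$ with
\[
\overline{D_k}\subset\{u_k<\theta_0/4\}\subset D_{k+1}\Subset\Omega.
\]

Suppose that $D_\infty=\bigcup_kD_k$ is not all of $\Omega$. Since $\Omega$ is connected, there is a ball $B(a,R)\subset D_\infty$, relatively compact in $\Omega$, whose boundary contains a point $p\notin D_\infty$. Fix $r_2>R$ with $B(a,r_2)\subset\Omega$. For each $r_1<R$, the ball $B(a,r_1)$ lies in $D_k$ for all large $k$. By \eqref{eq:spheres},
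\[
\limsup_{k\to\infty}u_k(p)\leq\frac{\log(R/r_1)}{\log(r_2/r_1)}.
\]
The right side tends to $0$ as $r_1\to R$. Thus $p\in D_{k+1}$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lempert}]
Suppose first that $\Omega$ contains no complex line. By Lempert's theorem \cite{L2,KW}, we have $c_{D_k}=l_{D_k}$ and $\gamma_{D_k}=\kappa_{D_k}$. All four quantities converge to those of $\Omega$ along an increasing exhaustion \cite{JP1}.

In general, assume that $0\in\Omega$. The domain $\Omega=\Omega^{**}$ is invariant under translation by the annihilator of $\Omega^*$. After a linear change of coordinates, $\Omega=\Omega'\times\C^m$, where $\Omega'$ is $\C$-convex and contains no complex line. The four invariants of $\Omega$ are the pullbacks of those of $\Omega'$. For $\Omega'$ the assertion has just been proved if its dimension is at least two, and it follows from the Riemann mapping theorem in dimension one. If $\Omega=\C^n$, all four invariants vanish.
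\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Bergman}]
The function $\kappa_\Omega(z;\cdot)=\gamma_\Omega(z;\cdot)$ is a norm, so $I_\Omega(z)$ is convex. The Azukawa metric lies between $\gamma_\Omega$ and $\kappa_\Omega$, so its indicatrix is also $I_\Omega(z)$. B\l ocki--Zwonek \cite{BZ} proved that on a pseudoconvex domain $K_\Omega(z)$ is at least the reciprocal of the volume of the Azukawa indicatrix. Finally, the Bergman metric of a bounded domain dominates $\gamma_\Omega$ (see \cite{JP1}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
Translate the compact set $E$ so that $0\in E$. Then $E$ spans $\C^n$, so the $\C$-convex domain $E^*$ contains no complex line. Let $D_k\ni0$ exhaust $E^*$ as in Theorem \ref{th:main}. By (B), the domains $(\overline{D_k})^*$ are strongly $\C$-convex and contain $E$. Their closures $D_k^*$ are compact and decrease to $E^{**}=E$.
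\end{proof}

\end{document}
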